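\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title[Non-Euclidean scissors congruence in dimension five]{Non-Euclidean Scissors Congruence and Algebraic $K$-Theory in Dimension Five}
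\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Scissors congruence in spherical and hyperbolic $3$-space is governed by the algebraic $K$-theory of $\C$, and Goncharov conjectured the same in every odd dimension. We treat dimension five, for arbitrary real polytopes. The cohomology of the Dehn complexes of $S^5$ and $H^5$ in degrees $2$ and $3$ is identified with the predicted eigenspaces of $K_4(\C)$ and $K_3(\C)$. The kernel of the Dehn invariant is the quotient of the predicted eigenspace of $K_5(\C)$ by a group of products, which is zero if the Beilinson--Soul\'e conjecture holds. Up to torsion, this reduces Hilbert's third problem in these two geometries to the injectivity of a regulator. The proof places both geometries inside the building of type $E_7$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

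Combinatorial $K$-theory, in the forms developed by Zakharevich \cite{Zak} and by Sarazola and Shapiro \cite{SS}, turns polytopes into a spectrum which has the formal properties of algebraic $K$-theory and whose $\pi_0$ is the scissors congruence group. Behind this analogy stands a stronger expectation: in spherical and hyperbolic geometry, scissors congruence should be computed by the algebraic $K$-theory of the complex numbers.

In dimension three this is a theorem, assembled by Dupont, Parry, Sah and Suslin from ideas of Bloch and Wigner \cite{DS,DPS,Sus}. The kernel and cokernel of the Dehn invariant are eigenspaces of complex conjugation on $K_3^{\mathrm{ind}}(\C)$ and $K_2(\C)$. Goncharov \cite{Gon} extended the Dehn invariant to a complex in every odd dimension and conjectured a similar description of its cohomology. In this paper we take up the next dimension.

Throughout, abelian groups are tensored with $\Q$ and Lie groups are made discrete when we take their homology. Let $X=X^5$ be $S^5$ or $H^5$. Write $\cP(X^n)$ for the scissors congruence group of $X^n$, taken modulo lunes in the spherical case. The \emph{Dehn complex} $\cD(X)$, placed in degrees $1,2,3$, is
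\[
\cP(X^5)\longrightarrow \big(\cP(X^3)\otimes\cP(S^1)\big)\oplus\big(\cP(X^1)\otimes \cP(S^3)\big)\longrightarrow \cP(X^1)\otimes\cP(S^1)\otimes\cP(S^1).
\]
In particular $H^1\cD(X)$ is the kernel of the Dehn invariant. Let $K_i^{(w)}(\C)^{\pm}$ be the part of $K_i(\C)$ of Adams weight $w$ on which conjugation acts by $\pm1$. Put $\eps=-$ for $S^5$ and $\eps=+$ for $H^5$. Our main result is Theorem \ref{comparison}.

\begin{theorem*}[Comparison]
For $X=S^5$ and $X=H^5$ there are isomorphisms
\[
H^3\cD(X)\cong K_3^{(3)}(\C)^\eps,\qquad H^2\cD(X)\cong K_4^{(3)}(\C)^\eps,
\]
and a surjection
\[
K_5^{(3)}(\C)^\eps\longrightarrow H^1\cD(X)
\]
whose kernel is contained in the group of products $\C^\times\cdot K_4^{(2)}(\C)$.
\end{theorem*}

The Beilinson--Soul\'e conjecture predicts that $K_4^{(2)}(\C)=0$. We do not prove this, so in degree $1$ our result falls short of an isomorphism by a conjecturally trivial group. For Hilbert's third problem, however, surjectivity is what matters: every difference of polytopes that the Dehn invariant cannot see comes from $K$-theory. Under the surjection, volume corresponds to the regulator $r\colon K_5(\C)\to\C/(2\pi i)^3\Q$, and we deduce the following (Theorem \ref{volume}).

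\begin{theorem*}[Volume]
Suppose that $r$ is injective on $K_5^{(3)}(\C)^\eps$. Then volume and Dehn invariants determine the scissors congruence class of a polytope in $X$ up to torsion. Conversely, if they do, then the kernel of $r$ on $K_5^{(3)}(\C)^\eps$ lies in $\C^\times\cdot K_4^{(2)}(\C)$.
\end{theorem*}

Injectivity of the regulator is open, as it is in dimension three.

The Dehn complex is known to be closely related to the homology of the isometry group; see Dupont \cite{Dup}, Cathelineau \cite{Cat} and Campbell--Zakharevich \cite{CZ}, and Malkiewich \cite{Mal} for the higher scissors congruence groups. The difficulty is that the relevant homology is twisted by the orientation character, and so disappears when $O(6)$ or $O(5,1)$ is enlarged. The isomorphisms $\mathrm{Spin}(6)\cong SU(4)$ and $\mathrm{Spin}(5,1)\cong SL_2(\Ham)$ give another route to $K$-theory, but degree five is outside the known stable range of these groups. For general linear groups of fields, unstable homology of this kind has been studied by Galatius--Kupers--Randal-Williams \cite{GKRW} and Kupers--Rudenko--Sierra \cite{KRS}. Their methods use unipotent subgroups, of which $SU(4)$ has none.

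We enlarge the geometry in a different direction. The subspaces of $X$ form a geometry of type $A_5$, and the diagram $E_7$ contains a copy of $A_5$ which cannot be lengthened to $A_6$. The only connected enlargement of it by one node has type $D_6$. This is the geometry of isometries between subspaces of $X$, and it folds back onto $X$ in two ways, so it imposes no new relations on polytopes. As a result the Dehn complex survives in the homology of the symmetry group of the $E_7$ geometry, which is $SU(8)$ or $SL_4(\Ham)$. These groups are large enough (Theorem \ref{stabilization}).

\begin{theorem*}[Stabilization]
In degrees at most $5$, the homology of $SU(8)$, resp.\ $SL_4(\Ham)$, is the free graded-commutative algebra on the part of $K_{\geq2}(\C)$ fixed by $g\mapsto {}^t\bar g^{-1}$, resp.\ $g\mapsto\bar g$.
\end{theorem*}

For $SU(8)$ the point is to identify the stable homology of the compact unitary groups. The closest earlier result we know is the comparison of $O(n)$ with $O(n,1)$ by B\"okstedt, Brun and Dupont \cite{BBD}, from which we take the use of Gram matrices and subdivision. For $SL_4(\Ham)$ we adapt an argument of \cite{GKRW}. Both proofs are in the appendices.

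\section{Preliminaries}

\subsection{Scissors congruence groups}\label{sec:scissors}

Let $X^n$ be $S^n$ or $H^n$. The group $P(X^n)$ is generated by compact $n$-dimensional polytopes, modulo cutting and isometry. We set $\cP(H^n)=P(H^n)$, and we let $\cP(S^n)$ be the quotient of $P(S^n)$ by the \emph{lunes}, that is, the suspensions of polytopes in $S^{n-1}$. Thus $\cP(H^1)=\R$ and $\cP(S^1)=\R/\pi\Q$.

\begin{defn}
For odd $i<n$, the \textbf{Dehn invariant} $P(X^n)\to P(X^i)\otimes\cP(S^{n-i-1})$ sends a polytope to $\sum_F[F]\otimes[\text{link of }F]$, summed over its $i$-dimensional faces. These maps descend to $\cP$, and their signed sums are the differentials of $\cD(X)$.
\end{defn}

We use the following description from \cite[Chapters 2 and 3]{Dup}; see also \cite{CZ}. Let $T(X^n)$ be the complex of flags of nonempty proper geodesic subspaces. Its reduced homology is concentrated in degree $n-1$, where we call it $\St(X^n)$. Sending a polytope to the signed sum of its complete flags of faces gives an isomorphism
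\[
\cP(X^n)\cong H_0(\Isom\, X^n;\St(X^n)\otimes\ori),
\]
where $\ori$ is the orientation character. The Dehn invariants are induced, up to sign, by restricting cycles to the links of vertices. Note that $\cP(S^n)=0$ for even $n$, since $-1$ acts trivially on $\St(S^n)$ and reverses orientation.

\subsection{Chamber-transitive actions}

Let $\Delta$ be a pure simplicial complex whose vertices have types in a finite set $I$, so that each chamber has one vertex of each type. Let a group $\Gamma$ act on $\Delta$, preserving types and transitively on chambers. Fix a chamber. For $J\subseteq I$, let $\sigma_J$ be its face with types $I\setminus J$, let $\Gamma_J$ be the stabilizer of $\sigma_J$, and let $\Delta_J$ be the link of $\sigma_J$. Thus $\Gamma_I=\Gamma$ and $\Delta_I=\Delta$.

\begin{lemma}\label{ss}
Suppose that the reduced homology of each $\Delta_J$ is concentrated in degree $|J|-1$, and call it $\St_J$. For a character $\chi\colon\Gamma\to\{\pm1\}$, let $C_J$ be the bar complex of $\Gamma_J$ with coefficients in $\chi$. Then the filtration $F_p=\sum_{|J|\le p}C_J$ gives a spectral sequence
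\[
E^1_{p,q}=\bigoplus_{|J|=p}H_q(\Gamma_J;\St_J\otimes\chi)\Longrightarrow H_{p+q}(\Gamma;\chi),
\]
whose first differential is a signed sum of restrictions to links.
\end{lemma}

\begin{proof}
Since $\Gamma_J\cap\Gamma_{J'}=\Gamma_{J\cap J'}$, each basis element of the bar complex lies in a smallest $C_J$. Hence $F_p/F_{p-1}$ is the sum over $|J|=p$ of the quotients $C_J/\sum_{J'\subsetneq J}C_{J'}$, and each denominator is the homotopy colimit of its terms. A chamber is a strict fundamental domain for $\Gamma_J$ on $\Delta_J$, so this homotopy colimit computes the equivariant homology of $\Delta_J$. The quotient therefore computes $H_{*-p}(\Gamma_J;\St_J\otimes\chi)$, and the boundary maps are as stated.
\end{proof}

\begin{ex}\label{classical}
Take $\Delta=T(X^5)$, $\Gamma=\Isom\,X^5$ and $\chi=\ori$. The terms for flags containing an even-dimensional subspace vanish, because the reflection in that subspace is central in the stabilizer and acts by $-1$. The row $q=0$ is then $\cD(X)$, in columns $p=5,4,3$. The edge homomorphism
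\[
c\colon H_5(\Isom\,X;\ori)\longrightarrow H^1\cD(X)\subseteq\cP(X)
\]
is, up to sign, the classical map taking $(g_0,\dots,g_5)$ to the simplex with vertices $g_ix$ for a base point $x$ \cite{Dup}.
\end{ex}

\subsection{The $K$-theory of $\C$}\label{sec:K}

We collect the facts that will be needed.

\begin{enumerate}
\item[(K1)] For $i\geq2$ we have $K_i(\C)=\bigoplus_{2\le w\le i}K_i^{(w)}(\C)$. The summand $K_i^{(i)}(\C)$ is spanned by symbols $\{a_1,\dots,a_i\}$. Weights add under products, and duality $g\mapsto{}^tg^{-1}$ acts by $(-1)^w$ in weight $w$ \cite{Sou}.
\item[(K2)] Under the product $*$ given by block sum, $H_*(GL(\C))$ is the free graded-commutative algebra on its primitives $K_{>0}(\C)$. Let $\pi$ be the projection to $K_*(\C)$ which kills $*$-products. If $Z$ is abelian and $Z\times\Gamma'$ acts on $\C^n$ by $\bigoplus_j\psi_j\otimes\rho_j$, with the $\psi_j$ characters, then
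\[
\pi\big((a_1\wedge\dots\wedge a_k)\times y\big)=\sum_j\{\psi_j(a_1),\dots,\psi_j(a_k)\}\cdot\pi(\rho_{j*}y)
\]
for $a_i\in Z$ and $y\in H_*(\Gamma')$. Here $\pi(\rho_{j*}1)=\dim\rho_j$. This expresses the fact that products in $K$-theory come from tensor products.
\item[(K3)] The group $K_2(\C)^+$ is spanned by the symbols $\{z,z'\}$ with $|z|=|z'|=1$ \cite{SW,DPS}.
\item[(K4)] The regulator $r\colon K_5(\C)\to\C/(2\pi i)^3\Q$, given by the Cheeger--Chern--Simons class $\hat c_3=r\circ\pi$, commutes with conjugation and vanishes on $\C^\times\cdot K_4(\C)$ \cite{CS,Kar87}.
\end{enumerate}

\begin{thm}[Stabilization]\label{stabilization}
The standard $8$-dimensional complex representation of $SU(8)$, resp.\ $SL_4(\Ham)$, is injective on homology in degrees at most $5$. In these degrees its image in $H_*(GL(\C))$ is the subalgebra generated by the elements of $K_{\ge2}(\C)$ fixed by $g\mapsto{}^t\bar g^{-1}$, resp.\ $g\mapsto\bar g$.
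\end{thm}

\begin{proof}
The map $H_d(U(n))\to H_d(U(n+1))$ is bijective for $d<n$ by \cite{Sah86}, and the stable homology is computed in Theorem \ref{unitary}. The map $H_d(GL_4(\Ham))\to H_d(GL(\Ham))$ is bijective for $d\le5$ by Theorem \ref{quaternions}, and transfers identify $K_*(\Ham)$ with $K_*(\R)=K_*(\C)^+$.

It remains to pass to the special groups. Up to a finite central subgroup, $U(n)$ is $SU(n)\times S^1$, and $GL_n(\Ham)=SL_n(\Ham)\times\R_{>0}$. So the homology of the special group is the subspace of the homology of the full group on which the coaction defined by the determinant is trivial. This description is compatible with stabilization. Stably, it removes the generators in $K_1$.
\end{proof}

\section{Two geometries of type $E_7$}

\subsection{The groups}

Let $G$ be the group of real points of the split adjoint group of type $E_7$. We number the nodes as follows.
\[
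\begin{array}{ccccccccccc}
&&&&2\\
&&&&|\\
1&-&3&-&4&-&5&-&6&-&7
\end{array}
\]
Let $I=\{1,\dots,7\}$, and write $\hat\imath=I\setminus\{i\}$. Fix a split maximal torus, a chamber of its apartment in the Tits building of $G$, and a Cartan involution $\theta$ inverting the torus. Let $m_i=\omega_i^\vee(-1)$, where $\omega_i^\vee$ is the $i$th fundamental coweight. The $m_i$ generate a group $M\cong(\Z/2)^7$, and $m_i$ is central in the standard Levi subgroup of type $J$ whenever $i\notin J$.

The group $G$ has two components. Let $\chi\colon G\to\{\pm1\}$ be the corresponding character. For a coweight $\lambda$, we have $\chi(\lambda(-1))=1$ exactly when $\lambda$ is in the coroot lattice. Hence
\begin{equation}\label{chi}
\chi(m_i)=-1\quad\text{if and only if}\quad i\in\{2,5,7\}.
\end{equation}

\begin{defn}
Let $\theta_X=\theta$ if $X=S^5$, and $\theta_X=\theta\circ\mathrm{Ad}(m_7)$ if $X=H^5$. Let $\Gamma^\circ$ be the identity component of the fixed group of $\theta_X$, and let $\Gamma=\Gamma^\circ M$. The \textbf{$E_7$ geometry of $X$} is the union $\Delta$ of the $\Gamma$-translates of the fixed chamber.
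\end{defn}

\begin{lemma}\label{groups}
The kernel of $\chi$ on $\Gamma$ is $\Gamma^\circ$. This group is a quotient of $SU(8)$ if $X=S^5$, and of $SL_4(\Ham)$ if $X=H^5$, by a finite central subgroup. Conjugation by $m_7$ takes the $8$-dimensional representation to its dual.
\end{lemma}

\begin{proof}
The kernel of $\chi$ on $M$ is generated by the elements $\alpha_i^\vee(-1)$. For $i\ne7$ these lie in circle subgroups of $\Gamma^\circ$. Also $\alpha_7^\vee(-1)=\alpha_2^\vee(-1)\alpha_5^\vee(-1)$, since $\alpha_2^\vee+\alpha_5^\vee+\alpha_7^\vee$ is twice a coweight. This gives the first claim.

The fixed Lie algebra of $\theta$ is $\mathfrak{su}(8)$. The subalgebra of it fixed by $m_7$ is the maximal compact subalgebra $\mathfrak{sp}(4)$ of split $E_6$. The two involutions $\theta_X$ are conjugate over $\C$. So for $X=H^5$ we obtain the real form of $\mathfrak{sl}_8(\C)$ with maximal compact subalgebra $\mathfrak{sp}(4)$, which is $\mathfrak{sl}_4(\Ham)$. Finally, an involution of $\mathfrak{sl}_8(\C)$ whose fixed algebra is symplectic is outer.
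\end{proof}

\subsection{Acyclicity}

For $X=S^5$, the group $\Gamma$ is maximal compact in $G$, so $\Delta$ is the whole building by the Iwasawa decomposition. The hypothesis of Lemma \ref{ss} is then the Solomon--Tits theorem. We now verify it for $X=H^5$.

Call the vertices of type $7$ \emph{points}, and let $p_0$ be the point of the fixed chamber. The unipotent radical $N$ of the parabolic subgroup opposite to $p_0$ is a real vector space. We identify it with the Zariski open set of points $Np_0$. The points of $N$ incident with $\sigma_J$ form the linear subspace in which $N$ meets the Levi subgroup of type $J$. Consequently, the points of $N$ incident with any simplex $\sigma$ form an affine subspace $A_\sigma$, possibly empty. Translations and positive dilations of $N$ extend to automorphisms of the building. For $\Omega\subseteq N$, let $\Delta(\Omega)$ be the union of the chambers whose point lies in $\Omega$.

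\begin{lemma}\label{convex}
For $X=H^5$, the orbit $\Omega=\Gamma p_0$ is an open convex subset of $N$, and $\Delta=\Delta(\Omega)$.
\end{lemma}

\begin{proof}
Let $s$ be the conjugation of $G_\C$ with fixed group $G$. The conjugation $s\theta_X$ commutes with $s$ and defines the Hermitian real form, whose maximal compact subgroup has type $E_6\times U(1)$. The orbit of $p_0$ under its identity component is Harish-Chandra's bounded symmetric domain in $N_\C$, which is convex \cite{Wolf}. The involution $s$ is an isometry of this domain fixing $p_0$. Its fixed set is the orbit $\Gamma^\circ p_0=\Omega$, and is also the intersection of the domain with $N$. The stabilizer of $p_0$ in $\Gamma$ contains a maximal compact subgroup of split $E_6$, so it is transitive on the chambers through $p_0$.
\end{proof}

The link $\Delta_J$ is a join, with one factor for each component of $J$. The factors for components not containing $7$ are buildings. The remaining factor is again of the form $\Delta(\Omega)$ for an open convex set, now in the building of a Levi subgroup. So the following proposition suffices. When $\Omega=N$ and the type is classical, it is a case of Abramenko's theorem on opposite geometries \cite{Abr}.

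\begin{prop}\label{acyclic}
Consider the building of a split real simple group of rank $n$, and a type of vertex whose stabilizer has abelian unipotent radical. With the notation above, let $\Omega\subseteq N$ be nonempty, open and convex. Then $\tilde H_i(\Delta(\Omega))=0$ for $i<n-1$.
\end{prop}

\begin{proof}
We first fill cycles in $\Delta(N)$, then control the size of the fillings, and finally subdivide.

\emph{Step 1.} The chambers of $\Delta(N)$ form a Zariski open subset $U$ of the flag variety. Let $b\in U$, let $\Sigma$ be an apartment containing $b$, and let $R_b$ be the unipotent radical of the stabilizer of $b$. For each chamber $b'$ of $\Sigma$, the Schubert cell $R_bb'$ has $b$ in its closure, so it meets $U$. Hence $u\Sigma\subseteq\Delta(N)$ for all $u$ in a nonempty Zariski open subset of $R_b$. Equivalently, a generic chamber $b_0$ is opposite to $b$, and spans with $b$ an apartment inside $\Delta(N)$.

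Given $b_1,\dots,b_k\in U$, choose $b_0$ generic for all of them, and let $Z\subseteq\Delta(N)$ be the union of the $k$ resulting apartments. With each of its chambers, $Z$ contains all minimal galleries from that chamber to $b_0$. Adding chambers in order of their distance from $b_0$, as in the proof of the Solomon--Tits theorem, shows that $\tilde H_i(Z)=0$ for $i<n-1$.

\emph{Step 2.} For a set $A$, let $C_*(A)$ be the chain complex on all tuples of elements of $A$. For $S\subseteq N$, let $\cT(S)$ be the total complex of the double complex $\bigoplus_\sigma C_*(A_\sigma\cap S)$, where $\sigma$ runs over the nonempty simplices of the building. Since $C_*(A)$ has the homology of a point for $A\neq\varnothing$, the homology of $\cT(S)$ is that of $\Delta(S)$. We claim:

\begin{quote}
For each $k$ there are $k'$ and $R$ with the following property. A reduced cycle of degree less than $n-1$ in $\cT(N)$, involving at most $k$ generators and with all its points in a ball of radius $\rho$, bounds a chain involving at most $k'$ generators and with all its points in the concentric ball of radius $R\rho$.
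\end{quote}

By translating and dilating we may use the closed unit ball. For each generator $(\sigma;x_0,\dots,x_j)$ of the cycle and each $i$, choose a chamber containing $\sigma$ and $x_i$. Apply Step 1 to these boundedly many chambers. Consider the generators with $\sigma$ in $Z$ and with all $x_i$ vertices of $Z$. They span a subcomplex of bounded size in each degree, which contains the cycle. Its homology is that of $Z$, because each simplex of $Z$ is incident with a point of $Z$. So the cycle bounds there.

The chambers whose point lies in the unit ball form a compact set. A choice of $b_0$ that works for one tuple of them works for all nearby tuples, and the points of $Z$ then vary continuously. Compactness gives a uniform $R$.

\emph{Step 3.} Let $p\colon\cT(N)\to C_*(N)$ be the chain map which forgets $\sigma$ when it is a vertex and is zero otherwise. Fix $\rho>0$, and call a generator \emph{small} if its set of points has diameter at most $\rho$. By Step 2 and induction on the degree, we can define
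\begin{itemize}
\item an augmentation-preserving chain map $\Psi$ from small tuples of degree at most $n-1$ to $\cT(N)$, and
\item a homotopy $h$ with $\partial h+h\partial=1-\Psi p$ on the small generators of $\cT(N)$ of degree at most $n-2$.
\end{itemize}
At each stage the cycle to be filled involves boundedly many generators. So $\Psi$ and $h$ move points a distance at most $R'\rho$, with $R'$ independent of $\rho$.

Let $\zeta$ be a reduced cycle of $\cT(\Omega)$ of degree at most $n-2$, and let $Q\subseteq\Omega$ be the convex hull of its points. Write $p\zeta=\partial\eta$ in $C_*(Q)$. Barycentric subdivision of tuples is natural for affine maps. It therefore acts on $\cT(Q)$, commutes with $p$, and is homotopic to the identity. Choose $\rho$ so that the closed $R'\rho$-neighborhood of $Q$ lies in $\Omega$, and subdivide until $\zeta$ and $\eta$ are small. Then $\zeta=\partial(h\zeta+\Psi\eta)$ in $\cT(\Omega)$.
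\end{proof}

\subsection{The residues}\label{sec:residues}

The stabilizer $\Gamma_J$ is the intersection of $\Gamma$ with the Levi subgroup of type $J$, since $\theta_X$ carries each standard parabolic subgroup to its opposite. We have $\Gamma_J=\Gamma_J^\circ M$. This is standard when $\Gamma_J$ is maximal compact in the Levi subgroup. Otherwise $X=H^5$ and $7\in J$, and it holds because $\Gamma_J$ acts transitively on the connected set $A_{\sigma_J}\cap\Omega$, with stabilizer $\Gamma_{J\setminus\{7\}}$.

The group $\Gamma_J^\circ$ is an almost direct product over the components of $J$, and $\St_J$ is the corresponding tensor product. The element $m_i$ acts only on the factor containing $i$. By \eqref{chi} and the K\"unneth formula, we obtain the following.

\begin{lemma}\label{kunneth}
The groups $H_*(\Gamma_J;\St_J\otimes\chi)$ and $H_*(\Gamma_J;\chi)$ vanish unless $J\supseteq\{2,5,7\}$. In that case they are tensor products over the components $J'$ of $J$. The factor for $J'$ is the corresponding homology of the group generated by $\Gamma_{J'}^\circ$ and the $m_i$ with $i\in J'$.
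\end{lemma}

We need to know these factors in types $A$ and $D$.

\begin{ex}[Type $A$]\label{typeA}
On $PGL_n(\R)$ the involution $\theta$ is $g\mapsto{}^tg^{-1}$, and the $k$th element $m_i$ along the chain negates the first $k$ coordinates. When the chain begins at $7$, composing $\theta$ with $\mathrm{Ad}(m_7)$ changes the sign of the first coordinate of the quadratic form. We get the following table.
\[
\begin{array}{c|ccc|cc|cc}
\text{component}&\{7\}&\{5,6,7\}&\{2,4,5,6,7\}&\{2\},\{5\}&\{2,4,5\}&\{1\},\{3\}&\{1,3\}\\ \hline
\text{link}&T(X^1)&T(X^3)&T(X^5)&T(S^1)&T(S^3)&T(S^1)&T(S^2)\\
\chi&\ori&\ori&\ori&\ori&\ori&1&1
\end{array}
\]
In each case the group acts with finite kernel, through the full isometry group (modulo $\pm1$ for spheres).
\end{ex}

\begin{ex}[Type $D$]\label{typeD}
Let $J'=\{2,3,4,5\}$ and $Y=S^3$, or let $J'=\hat1$ and $Y=X^5$. The building of type $J'$ consists of the isotropic subspaces of a split quadratic space with hyperbolic basis $e_i,f_i$. The nodes $2$ and $3$ are the two families of maximal ones. The involution $\theta$ is conjugation by the swap $e_i\leftrightarrow f_i$, and in the second case $m_7$ negates $e_1$ and $f_1$.

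So $\theta_X$ splits the quadratic space as $V\oplus(-V)$, where $V$ is the Euclidean or Lorentzian space in which $Y$ lies, and $\Gamma_{J'}^\circ$ acts through $SO(V)^\circ\times SO(V)^\circ$. The subspaces that occur in $\Delta_{J'}$ are the graphs of isometries between geodesic subspaces of $Y$. The complex of flags of such graphs is a subdivision of $\Delta_{J'}$. The two families of maximal subspaces are the orientation-preserving and the orientation-reversing isometries of $Y$.
\end{ex}

\section{The Folding Lemma}

Let $A=\{2,4,5,6,7\}$. By Example \ref{typeA}, the terms with $J\subseteq A$ in the spectral sequence for $\Gamma$ form the spectral sequence of Example \ref{classical}. In this section we show that the other two nodes do not disturb its bottom row.

\begin{lemma}[Folding]\label{folding}
Let $J'$ and $Y$ be as in Example \ref{typeD}. Then the map $\St_{J'}\to\cP(Y)$, obtained by restricting a cycle to the links of the vertices of type $3$ and adding the resulting classes, is zero.
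\end{lemma}

\begin{proof}
In the complex of flags of graphs, every chamber ends with the graph $L_g$ of an isometry $g$ of $Y$. Write a top-dimensional cycle as $\sum_g z_g* L_g$, where $z_g\in\St(L_g)$ and $*$ denotes the join. The terms of its boundary that omit the last vertex give $\sum_gz_g=0$.

Let $p_1$ and $p_2$ send a graph to its source and target. Then
\[
\sum_gp_1z_g=0\qquad\text{and}\qquad\sum_gp_2z_g=0
\]
in $\St(Y)$. Let $x_g\in\cP(Y)$ be the class of $p_1z_g$. Since $p_2z_g=g\,p_1z_g$, the two equations give
\[
\sum_gx_g=0\qquad\text{and}\qquad\sum_g\ori(g)\,x_g=0.
\]
Hence the sum of the $x_g$ over either family is zero.

The connected group $\Gamma_{J'}^\circ$ is transitive on each family, lies in the kernel of $\chi$, and acts on sources by orientation-preserving isometries. So the map in the statement is, up to sign, one of these two sums.
\end{proof}

\begin{prop}\label{homology}
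There are isomorphisms $H_3(\Gamma;\chi)\cong H^3\cD(X)$ and $H_4(\Gamma;\chi)\cong H^2\cD(X)$, and an exact sequence
\[
H_5(\Gamma_{\hat4};\chi)\oplus H_5(\Gamma_{\hat6};\chi)\longrightarrow H_5(\Gamma;\chi)\xrightarrow{\ \Phi\ }H^1\cD(X)\longrightarrow0.
\]
The inclusion $\Gamma_A\subseteq\Gamma$ is an isomorphism on $H_3(-;\chi)$. The restriction of $\Phi$ to $H_5(\Gamma_A;\chi)\cong H_5(\Isom\,X;\ori)$ is the map $c$, and $c$ is surjective.
\end{prop}

\begin{proof}
We use the spectral sequence of Lemma \ref{ss}. By Lemma \ref{kunneth} only sets $J\supseteq\{2,5,7\}$ contribute, so $E^1_{p,q}=0$ for $p<3$.

Consider $J=\{2,5,7\}$. All smaller sets contribute zero, so $E^1_{3,q}=H_{3+q}(\Gamma_J;\chi)$. Each of its three factors is the part of the exterior algebra on $S^1$ or $\R$ on which inversion acts by $-1$. It is concentrated in odd degrees. Hence $E^1_{3,1}=0$.

Next we show that $\cD(X)$ is a direct summand of the row $q=0$. It is the subcomplex indexed by the sets $J\subseteq A$. A differential into the term $J\subseteq A$ from outside must come from $J\cup\{1\}$ or $J\cup\{3\}$.

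Suppose that the new node is isolated. The source then has a tensor factor $H_0(O(2);\St(S^1))$. This is zero, because $\St(S^1)$ is spanned by differences of two lines, and any two lines are exchanged by a reflection.

The new node fails to be isolated only for $\{2,3,4,5,7\}$ and $\hat1$, with the node $3$ removed. These two maps vanish by Lemma \ref{folding}. So $\cD(X)$ is a summand. Moreover, it is the whole row in the columns $p\le4$.

It follows that $H_3(\Gamma;\chi)=E^2_{3,0}=H^3\cD(X)$ and $H_4(\Gamma;\chi)=E^2_{4,0}=H^2\cD(X)$. Since $E^1_{3,1}=0$, the edge map $H_5(\Gamma;\chi)\to E^2_{5,0}$ is surjective. Let $\Phi$ be its composite with the projection to the summand $H^1\cD(X)$. The same arguments apply to $\Gamma_A$, which gives the assertions about this subgroup.

It remains to find the kernel of $\Phi$. Let $F'$ be the sum of the $C_J$ with $|J|\le5$ and $J\ne A$. Then $H_5(F_5/F')=\cP(X)$, and $\Phi$ is computed by representing a class in $F_5$ and projecting it to $F_5/F'$. So $\ker\Phi$ is the image of $H_5(F')$.

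Let $F''=C_{\hat4}+C_{\hat6}$. A set $J\neq A$ with $|J|\leq5$ which contains $4$ and $6$ must omit one of $2,5,7$. Hence $F'\cap F''\to F'$ is a quasi-isomorphism. The map $F'\cap F''\to F''$ is surjective on $H_5$, since its cokernel lies in column $6$. Therefore $\ker\Phi$ is the image of $H_5(F'')$.

Finally, $C_{\hat4}\cap C_{\hat6}=C_{\{1,2,3,5,7\}}$. Its homology is the tensor product of $H_*(SO(3))$ with three factors concentrated in odd degrees. As $H_1(SO(3))=0$, it vanishes in degree $4$. By Mayer--Vietoris, $H_5(C_{\hat4})\oplus H_5(C_{\hat6})$ surjects onto $H_5(F'')$.
\end{proof}

\begin{rmk}
The choice of $A$ matters. The chain $\{3,4,5,6,7\}$ lies in a subdiagram of type $A_6$ and contributes nothing. For $S^7$, the corresponding construction would need the affine diagram $E_9$, whose building is not spherical.
\end{rmk}

\section{The Comparison Theorem}

We now translate Proposition \ref{homology} into $K$-theory. By Lemma \ref{groups}, $H_*(\Gamma;\chi)$ is the part of $H_*(\Gamma^\circ)$ on which duality acts by $-1$. Theorem \ref{stabilization} and (K1) identify it with the part of odd total weight:
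\begin{equation}\label{weights}
\begin{gathered}
H_3(\Gamma;\chi)=K_3^{(3)}(\C)^\eps,\qquad H_4(\Gamma;\chi)=K_4^{(3)}(\C)^\eps,\\
H_5(\Gamma;\chi)=K_5^{(3)}(\C)^\eps\ \oplus\ K_5^{(5)}(\C)^\eps\ \oplus\ \big(K_3^{(3)}(\C)^\eps*K_2(\C)^+\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{products}
We have $\pi(\ker\Phi)\subseteq\C^\times\cdot K_4(\C)$.
\end{lemma}

\begin{proof}
The node $2$ is isolated in $\hat4$, and the node $7$ is isolated in $\hat6$. So, up to finite central subgroups, each of $\Gamma_{\hat4}^\circ$ and $\Gamma_{\hat6}^\circ$ is a product $Z\times\Gamma'$ with $Z$ one-dimensional. The element $m_2$, resp.\ $m_7$, inverts $Z$, centralizes $\Gamma'$, and has $\chi=-1$. Thus the homology with coefficients in $\chi$ lies in $\bigoplus_{k\text{ odd}}H_k(Z)\otimes H_*(\Gamma')$. Now apply (K2) and Proposition \ref{homology}.
\end{proof}

\begin{lemma}\label{weightfive}
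The map $\Phi$ vanishes on the last two summands of $H_5(\Gamma;\chi)$ in \eqref{weights}.
\end{lemma}

\begin{proof}
We work in $SU(8)$ or $SL_4(\Ham)$. The component $\{1,\dots,5\}$ of $\hat6$ has type $D_5$. It contributes the subalgebra $\mathfrak{so}(5)\oplus\mathfrak{so}(5)=\mathfrak{sp}(2)\oplus\mathfrak{sp}(2)$, whose only faithful $8$-dimensional representation is $\C^4\oplus\C^4$. The node $7$ contributes a one-dimensional group centralizing it. This group consists of the scalars $(t,t^{-1})$ on the two blocks, where $t$ ranges over $Z=S^1$ for $X=S^5$ and over $Z=\R_{>0}$ for $X=H^5$.

Let $e_1,\dots,e_4$ be the standard cocharacters of a maximal torus of $Sp(2)\times Sp(2)$. Then $e_i(z)$ has eigenvalues $z,z^{-1}$ on a plane and is trivial on the other three planes. On the $i$th plane $t$ acts by $t^{s_i}$, where $s=(1,1,-1,-1)$. For $t\in Z$ and $z_1,\dots,z_4\in S^1$, put
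\[
y_{ij}=t\wedge e_i(z_1)\wedge e_i(z_2)\wedge e_j(z_3)\wedge e_j(z_4).
\]
This class comes from $\Gamma_{\hat6}^\circ$ and is negated by $m_7$, so it lies in $\ker\Phi$.

The map to $H_*(GL(\C))$ respects coproducts. So the image of $y_{ij}$ is the sum, over all partitions of its five factors into blocks, of the signed $*$-product of the values of $\pi$ on the blocks. By (K2), a block contributes zero if it consists of $t$ alone, if it contains an odd number of the $z_a$, or if it involves two different cocharacters $e_i$ and $e_j$. For $i\ne j$ this gives
\[
y_{ij}=4s_i\,\{t,z_1,z_2\}*\{z_3,z_4\}+4s_j\,\{t,z_3,z_4\}*\{z_1,z_2\}.
\]
Adding $y_{12}$ and $y_{13}$, we see that $\Phi$ kills every class $\{t,z_1,z_2\}*\{z_3,z_4\}$. The class $y_{11}$ is $2\{t,z_1,z_2,z_3,z_4\}$ plus classes of this form, so $\Phi$ kills these symbols too.

Now $\C^\times=\R_{>0}\times S^1$. By (K3), two positive real entries in a symbol can be traded for sums of pairs of entries in $S^1$. Hence $K_3^{(3)}(\C)^\eps$ and $K_5^{(5)}(\C)^\eps$ are spanned by symbols with one entry in $Z$ and the others in $S^1$. The classes above therefore span both summands.
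\end{proof}

\begin{thm}[Comparison]\label{comparison}
We have $H^3\cD(X)\cong K_3^{(3)}(\C)^\eps$ and $H^2\cD(X)\cong K_4^{(3)}(\C)^\eps$. The map
\[
\Phi\colon K_5^{(3)}(\C)^\eps\longrightarrow H^1\cD(X)
\]
is surjective, and its kernel is contained in $\C^\times\cdot K_4^{(2)}(\C)$.
\end{thm}

\begin{proof}
The isomorphisms follow from Proposition \ref{homology} and \eqref{weights}. Surjectivity follows from the same proposition and Lemma \ref{weightfive}. Suppose that $\zeta\in K_5^{(3)}(\C)^\eps$ lies in the kernel. Then $\zeta=\pi(\zeta)$ belongs to $\C^\times\cdot K_4(\C)$ by Lemma \ref{products}, and the weight $3$ part of this group is $\C^\times\cdot K_4^{(2)}(\C)$.
\end{proof}

\section{The Volume Theorem}

Lunes have volume, so in the spherical case we must first return from $\cP(S^5)$ to $P(S^5)$. Let $B(X)$ be the kernel of the Dehn invariants on $P(X)$, taken modulo $\Q[S^5]$ when $X=S^5$. Volume is defined on $B(X)$, with values in $\R/\pi^3\Q$ or $\R$.

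\begin{lemma}\label{lunes}
The natural map $B(X)\to H^1\cD(X)$ is an isomorphism.
\end{lemma}

\begin{proof}
There is nothing to prove for $H^5$. Since $\cP(S^4)=0$, a combination of lunes in $S^5$ is a join $S^1*y$ with $y\in P(S^3)$. Its Dehn invariant in $P(S^1)\otimes\cP(S^3)$ is $[S^1]\otimes y$. If this vanishes, then $y$ is a combination of lunes, so $S^1*y=S^3*\alpha$ with $\alpha\in P(S^1)$. The other Dehn invariant is now $[S^3]\otimes\alpha$. If it vanishes too, then $\alpha\in\pi\Q$, and our class lies in $\Q[S^5]$. This proves injectivity.

For surjectivity, recall that the classical map $c$ takes values in $P(S^5)/\Q[S^5]$ \cite{Dup}. Its values have zero Dehn invariants, because the links around each face of a cycle add up to a multiple of the whole sphere. By Proposition \ref{homology}, $c$ maps onto $H^1\cD(X)$.
\end{proof}

We may therefore speak of volume on $H^1\cD(X)$. Note that $r$ maps $K_5(\C)^+$ to $\R$ and $K_5(\C)^-$ to $i\R/i\pi^3\Q$.

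\begin{thm}[Volume]\label{volume}
On $K_5^{(3)}(\C)^\eps$, the maps $\vol\circ\Phi$ and $r$ agree up to a nonzero constant. Consequently:
\begin{enumerate}
\item if $r$ is injective on $K_5^{(3)}(\C)^\eps$, then volume and Dehn invariants separate the elements of $P(X)$;
\item if they separate the elements of $P(X)$, then the kernel of $r$ on $K_5^{(3)}(\C)^\eps$ is contained in $\C^\times\cdot K_4^{(2)}(\C)$.
\end{enumerate}
\end{thm}

\begin{proof}
The map $\vol\circ c$ is a nonzero multiple of the Cheeger--Simons secondary class of the Euler class, for both $SO(6)$ and $SO(5,1)$; see \cite{CS} and \cite[Chapter 10]{Dup}.

Let $\rho$ be the restriction of the $8$-dimensional representation to the spin cover of $\Gamma_A^\circ$. It is not self-dual. Otherwise the image of $H_3(\Gamma_A;\chi)$ in $H_3(GL(\C))$ would be both fixed and negated by duality, whereas this image is $K_3^{(3)}(\C)^\eps\neq0$.

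The irreducible representations of $\mathfrak{so}_6(\C)$ of dimension at most $8$ are the trivial, vector and half-spin representations. The first two have $c_3=0$. The half-spin representations are dual to each other, and their classes $c_3$ are plus and minus the Euler class. So $c_3(\rho)$ is a nonzero multiple of the Euler class. By naturality of secondary classes, $r\circ\pi$ and $\vol\circ c$ agree on $H_5(\Gamma_A;\chi)$ up to a nonzero constant.

By Proposition \ref{homology}, every element of $H_5(\Gamma;\chi)$ is the sum of a class from $\Gamma_A$ and an element of $\ker\Phi$. Both $\vol\circ\Phi$ and $r\circ\pi$ vanish on $\ker\Phi$, the latter by Lemma \ref{products} and (K4). This proves the first assertion.

By Lemma \ref{lunes}, volume and Dehn invariants separate the elements of $P(X)$ exactly when volume is injective on $H^1\cD(X)$. Statements (1) and (2) now follow from Theorem \ref{comparison}.
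\end{proof}

\appendix

\section{The Stable Homology of the Unitary Groups}

Let $K^{\mathrm{pos}}$ be the $K$-theory spectrum of the discrete groupoid of positive definite Hermitian spaces under orthogonal sum. By the group completion theorem, $H_*(U(\infty))$ is the free graded-commutative algebra on $\pi_{>0}K^{\mathrm{pos}}$.

\begin{thm}\label{unitary}
For $i>0$, the forgetful map identifies $\pi_iK^{\mathrm{pos}}$ with the subspace of $K_i(\C)$ fixed by $g\mapsto{}^t\bar g^{-1}$.
\end{thm}

We compare definite forms with arbitrary ones. Let $\cE_q$ be the discrete category whose objects are nondegenerate Hermitian spaces with exactly $q$ negative directions, and whose morphisms are isometric embeddings.

\begin{lemma}\label{gram}
The nerve of $\cE_q$ has the homology of the classifying space $BU(q)^{\mathrm{top}}$ of the topological group $U(q)$.
\end{lemma}

\begin{proof}
Let $Y_k$ be the set of Hermitian forms on $(\C^q)^{k+1}$ which have exactly $q$ negative eigenvalues and whose $k+1$ diagonal blocks are negative definite. These sets form a simplicial set $Y$ under pullback. Order $Y_k$ by setting $g\le g'$ when $g'-g$ is positive semidefinite. If $g\in Y_k$ and $g\le g'$, then $g'\in Y_k$ as soon as its diagonal blocks are negative definite. In particular $\{g'\in Y_k: g'\geq g\}$ is convex.

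\emph{Step 1: $\cE_q$ is equivalent to $Y$.} For $V$ in $\cE_q$, let $F(V)$ be the nonempty set of linear maps $\C^q\to V$ along which the form pulls back to a negative definite one. The simplicial set $F(V)^{\bullet+1}$ is contractible.

An element of $F(V)^{k+1}$ has a Gram matrix $g\in Y_k$. Its span contains a maximal negative definite subspace of $V$, and so is nondegenerate. The element is therefore the same as an isometric embedding of $(\C^q)^{k+1}/\mathrm{rad}\,g$ in $V$. So $F^{k+1}$ is a coproduct of representable functors indexed by $Y_k$. Taking homotopy colimits over $\cE_q$ proves the claim.

\emph{Step 2: $Y$ is equivalent to the levelwise nerve of $(Y,\le)$.} Fix $p$. A chain of length $p$ in $Y_k$ consists of its least element $g$ and positive semidefinite increments $h_1,\dots,h_p$. Given a map $a\colon[k]\to[1]$, replace by zero the block rows and columns of every $h_j$ indexed by $a^{-1}(1)$. The result is again a chain in $Y_k$. This is a simplicial deformation retraction from the chains of length $p$ onto $Y$.

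\emph{Step 3: the nerve of $(Y_k,\le)$ is equivalent to $Y_k$ with its Euclidean topology.} Affine interpolation along chains gives a map from the nerve to $Y_k^{\mathrm{top}}$, natural in $k$.

Let $f\colon P\to Y_k^{\mathrm{top}}$ be a map from a finite polyhedron of dimension $d$. Choose $\delta>0$ so that $f+(d+2)\delta$ still has negative definite diagonal blocks; scalars stand for multiples of the identity. Subdivide $P$ so that $f$ varies by less than $\delta$ in operator norm on each simplex. Send the barycenter $b$ of each $i$-simplex to $f(b)+(i+1)\delta$. This assignment is order-preserving, so it defines a map $f'$ from $P$ to the nerve. Its affine interpolation lies between $f$ and $f+(d+2)\delta$, and so is linearly homotopic to $f$ within $Y_k$.

Suppose that, on a subcomplex of $P$, the map $f$ already came from a simplicial map to the nerve. On a simplex of that subcomplex with least vertex $g$, the given map and $f'$ both land in the contractible subposet $\{g'\geq g\}$. The linear homotopy stays in the corresponding convex set. By the carrier lemma the two maps are homotopic, compatibly with the linear homotopy. Thus interpolation is a weak equivalence.

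\emph{Step 4: $Y^{\mathrm{top}}$ is equivalent to $BU(q)^{\mathrm{top}}$.} The forms of rank $q$ with all diagonal blocks $-1$ make up a simplicial subspace, which is the nerve of the topological group $U(q)$. Its inclusion is a levelwise equivalence. Indeed, the Schur complement of the first block of $g\in Y_k$ is positive semidefinite. Scaling it to zero retracts $Y_k^{\mathrm{top}}$ onto the forms of rank $q$. These form the space $U(q)\backslash GL_q(\C)^{k+1}$, which retracts onto $U(q)\backslash U(q)^{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
Let $GW$ be the $K$-theory spectrum of the discrete groupoid of all nondegenerate Hermitian spaces. The cofiber $C$ of $K^{\mathrm{pos}}\to GW$ is the group completion of the homotopy quotient of the one groupoid by the other. This quotient is $\coprod_q|\cE_q|$. By Lemma \ref{gram} and the group completion theorem, the Betti numbers of a component of $\Omega^\infty C$ are at most those of $BU^{\mathrm{top}}$.

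Passing to topological groupoids and taking the negative part of a form gives a map $\nu\colon GW\to ku$, which factors through $C$. It is surjective on rational homotopy groups. To see this, take a torsion-free cocompact lattice in $SU(n,n)$. By Hirzebruch proportionality \cite{Hir}, the Chern classes of the negative bundle on the locally symmetric space satisfy only the relations that they satisfy on the Grassmannian of $n$-planes in $\C^{2n}$. Letting $n$ grow, we find that $\nu$ is injective on the cohomology of $BU^{\mathrm{top}}$. Together with the bound on Betti numbers, this shows that $C\to ku$ is a rational equivalence. Therefore
\[
\pi_iK^{\mathrm{pos}}=\ker(\nu\colon\pi_iGW\to\pi_iku).
\]

Karoubi's fundamental theorem \cite{Kar80}, in the form given in \cite[Section 7]{Sch}, provides a fiber sequence $K(\C)_{hC_2}\to GW\to L$ in nonnegative degrees. Here $C_2$ acts by $s(g)={}^t\bar g^{-1}$, the first map is the hyperbolic map, and $\pi_iL$ has rank $1$ for even $i$ and rank $0$ for odd $i$. The composite of the hyperbolic map with $\nu$ is the usual map $K(\C)\to ku$. This is rationally zero in positive degrees, since flat bundles have trivial rational Chern classes. Comparing ranks shows that $\ker\nu$ is exactly the image of the hyperbolic map.

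The hyperbolic map factors through the $s$-coinvariants, and its composite with the forgetful map is $1+s$. So the forgetful map carries its image isomorphically onto the $s$-invariants.
\end{proof}

\section{Stability over the Quaternions}

\begin{thm}\label{quaternions}
We have $H_d(GL_n(\Ham),GL_{n-1}(\Ham))=0$ for $n\ge5$ and $d\le n+1$.
\end{thm}

\begin{proof}
Block sum makes $\bigoplus_nC_*(GL_n(\Ham);\Q)$ an $E_\infty$-algebra graded by rank. Choose a minimal commutative model $(\Sym\,\cL,\partial)$, and let $\cL_{n,d}$ be the space of generators of rank $n$ and degree $d$. Then $\cL_{1,0}$ is spanned by the class $\sigma$ that induces stabilization. The group in the statement is the homology of $\Sym\,\cL/(\sigma)$ in rank $n$ and degree $d$.

We first show that $\cL_{n,d}=0$ for $d<2n-2$, following the argument of \cite{GKRW} for fields. The twofold bar construction has homology $\Sym(\cL[2])$. Its rank $n$ part is the reduced $GL_n(\Ham)$-equivariant homology of the pointed bisimplicial set of decompositions $\Ham^n=\bigoplus V_{ij}$.

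Sending a decomposition to its two filtrations gives a map to $T\wedge T$. Here $T$ is the double suspension of the Tits building of $\Ham^n$, a wedge of $n$-spheres. Any two filtrations can be split simultaneously, so this map is bijective on orbits. It enlarges each stabilizer $\prod GL(V_{ij})$ by a unipotent normal subgroup. The element acting by $2^{i+j}$ on $V_{ij}$ is central in $\prod GL(V_{ij})$. It acts on the positive-degree homology of the unipotent subgroup with eigenvalues that are nontrivial powers of $2$. So the stabilizers have the same rational homology. Hence $\Sym(\cL[2])$ vanishes in rank $n$ below degree $2n$, as claimed.

Next, $H_2(GL_2(\Ham),GL_1(\Ham))=0$. Indeed, $H_1=\R_{>0}$ for both groups, and $H_2(GL_2(\Ham))$ is stable \cite{Sah86}. It is thus an extension of $\Lambda^2\R_{>0}$ by $K_2(\C)^+$. The subgroup $\R_{>0}\subset\Ham^\times$ accounts for the quotient, and $S^1\subset\Ham^\times$ accounts for the subgroup by (K3).

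Put $W=\cL_{1,1}$. The vanishing just proved says that $\cL_{2,2}=0$ and that $\partial\colon\cL_{2,3}\to\Lambda^2W$ is surjective modulo $\sigma$. Choose $W'\subseteq\cL_{2,3}$ mapping isomorphically to $\Lambda^2W$. The subalgebra $\Lambda(W\oplus W')$ of $\Sym\,\cL/(\sigma)$ is the standard complex for a free two-step nilpotent Lie algebra. By \cite{Sig}, its homology is the sum of the Schur functors $S_\lambda(W)$ over self-conjugate partitions $\lambda$. If $\lambda$ has $\ell$ diagonal boxes, then $S_\lambda(W)$ has rank $|\lambda|$ and involves $(|\lambda|-\ell)/2$ factors from $W'$.

Call $d-n$ the \emph{excess} of an element of rank $n$ and degree $d$. The homology of $\Lambda(W\oplus W')$ has excess $0$ only in ranks $0$ and $1$, and excess $1$ only in ranks $3$ and $4$. Every remaining generator has excess at least $1$, with equality only in ranks at most $3$.

Filter by degree in the remaining generators. The homology of $\Sym\,\cL/(\sigma)$ is then a subquotient of the tensor product of $H_*\Lambda(W\oplus W')$ with the free algebra on those generators. In this tensor product, every element of excess at most $1$ has rank at most $4$.
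\end{proof}

\end{document}
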